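\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\begin{center}
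{\large\bf A Higson--Kasparov Theorem for Discrete Quantum Groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove the Baum--Connes conjecture with arbitrary coefficients for every countable discrete quantum group with the central Haagerup property, with or without torsion. This class contains all unimodular discrete quantum groups with the Haagerup property, and hence all amenable unimodular ones. In the torsion-free case we obtain the strong form of the conjecture. It follows that the reduced $C^*$-algebras of these quantum groups satisfy the Universal Coefficient Theorem, and that the quantum Rosenberg conjecture is true: a countable unimodular discrete quantum group is amenable if and only if its reduced $C^*$-algebra is quasidiagonal. The proof replaces the infinite dimensional Bott periodicity of Higson and Kasparov by a perturbation argument in long braided tensor products.
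\end{abstract}

\noindent{\large Key words: Baum--Connes Conjecture, Discrete Quantum Group, Haagerup Property, Equivariant KK-Theory}

\section{Introduction}

\subsection{The classical Higson--Kasparov theorem}

For a countable group $\Gamma$ acting on a $C^*$-algebra $A$, the Baum--Connes conjecture predicts that the assembly map $K_*^{\rm top}(\Gamma;A)\to K_*(A\rtimes_r\Gamma)$ is bijective. Some hypothesis on $\Gamma$ is needed \cite{HLS}, and counterexamples with $A=\C$ have recently been announced \cite{OAI}. The basic positive result is due to Higson and Kasparov \cite{HK}: the conjecture holds for all $A$ when $\Gamma$ has the Haagerup property, for instance when $\Gamma$ is amenable. In the language of Meyer and Nest \cite{MN1}, they show that $\C$ lies in the localizing subcategory of $KK^\Gamma$ generated by proper algebras. Tu \cite{Tu} deduced the Universal Coefficient Theorem (UCT) for $C^*_r(\Gamma)$. This was one of the inputs in the proof of Rosenberg's conjecture, that amenable groups have quasidiagonal $C^*$-algebras \cite{TWW}.

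\subsection{Motivation for a quantum version}

Goswami and Kuku \cite{GK} formulated a Baum--Connes conjecture for discrete quantum groups, verified it for finite quantum groups, and left the infinite case open. The formulation now in general use is due to Meyer and Nest \cite{MN1,Me} in the torsion-free case, and to Arano and Skalski \cite{AS} in general (see also \cite{DMN}). We work with this formulation, and do not compare it with that of \cite{GK}.

The conjecture has been verified one family at a time. It is known for duals of compact connected groups \cite{MN2}, for the duals of $SU_q(2)$ and of the free orthogonal and unitary quantum groups \cite{V1,VV}, for those of quantum automorphism groups \cite{V2} and of certain free wreath products \cite{FM}, and, with trivial coefficients, for the dual of $SU_q(3)$ \cite{VY}. Twists of groups by $3$-cocycles are treated in \cite{AKK} by reduction to \cite{HK}. As Arano and Skalski point out, a method for general quantum groups has been lacking. For this reason they could prove the quantum Rosenberg conjecture only under a Baum--Connes hypothesis.

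The difficulty in adapting \cite{HK} is that its proper algebra is made of functions on a Hilbert space with values in a Clifford algebra. These are built from symmetric and exterior powers of a representation. For a quantum group, tensor powers carry at best an action of the braid group.

\subsection{Plan of the paper}

Our main result is Theorem \ref{main}:

\begin{quote}\em
Let $\Gamma$ be a countable discrete quantum group with the central Haagerup property. Then, in the Kasparov category of its Drinfeld double, $\C$ lies in the localizing subcategory generated by proper discrete algebras.
\end{quote}

\noindent Proper discrete algebras are the analogues of $c_0(X)$ for a proper $\Gamma$-set $X$. In 6.2 we deduce the following.

\begin{itemize}
\item[(a)] The assembly map of such a $\Gamma$ is an isomorphism for all coefficients.
\item[(b)] If $\Gamma$ is also torsion-free, it satisfies the strong Baum--Connes conjecture.
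\item[(c)] The algebra $C^*_r(\Gamma)$ satisfies the UCT, and so does every $C^*$-algebra with an ergodic action of the dual compact quantum group.
\item[(d)] Every countable amenable unimodular discrete quantum group has a quasidiagonal $C^*$-algebra.
\end{itemize}

Sections 2 and 3 fix notation and recall known facts. Section 4 constructs the proper algebras. The core of the paper is Section 5, which produces an almost invariant odd self-adjoint unitary.

The idea is as follows. The Haagerup property gives an almost invariant odd operator on a Fock space. The normalized sum of many anticommuting copies of it is equally close to being invariant, although no symmetric group acts. This sum has low energy only in states where a certain averaged observable is large. At a suitable length scale, such a state sees a braided commutative algebra on which $\Gamma$ acts properly. We use this to add an almost invariant term that raises the energy of these states. The main estimate shows that the new term almost anticommutes with the old one if it is spread thinly over many scales. Section 6 converts the resulting unitary into a statement in $KK$-theory.

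Several ingredients have familiar sources. The role of the almost invariant vectors comes from \cite{HK}, and the Fredholm module on the Fock space is Pimsner's \cite{Pi}. The commutativity of averaged observables is a braided variant of the quantum de Finetti principle \cite{St}. The choice of scale is the energy increment argument of combinatorics.

\section{Notes on notation}

\subsection{Hilbert spaces and operators}

Hilbert spaces are separable. We write $1[h\ge t]$ for a spectral projection and $\{a,b\}=ab+ba$. If $u,v$ are finite dimensional, an operator $K\ot u\to K\ot v$ is a matrix over $B(K)$, and we speak of its \emph{entries}. We often write $X$ for $X\ot1$.

\subsection{Yetter--Drinfeld modules}

Throughout, $\Gamma$ is a countable discrete quantum group and $G$ is its compact dual, with $C(G)=C^*_r(\Gamma)$. All actions are reduced. The category of finite dimensional unitary representations of $G$ is $\cC$, and $\Irr$ is its set of irreducible classes.

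A \emph{YD-module} is a unitary representation $K$ of $G$ with a unitary half-braiding $\sigma_x:x\ot K\to K\ot x$, $x\in\cC$. Equivalently, it is a unitary representation of the Drinfeld double. The action of $\Gamma$ on $B(K)$ has components
\[\al_x(T)=\sigma_x(1\ot T)\sigma_x^*\in B(K\ot x).\]
A \emph{YD-algebra} is a $C^*$-algebra with an action of the double, that is, with compatible actions of $G$ and $\Gamma$. The corresponding Kasparov category is denoted by $KK^{YD}$.

\subsection{Braided tensor products}

We use the following facts from \cite{BS,NV}.

For a YD-algebra $A$ and a $G$-algebra $B$, the braided tensor product $A\boxtimes B$ is a $G$-algebra, spanned by products $ab$. It is a YD-algebra if $B$ is one. As a $C^*$-algebra it involves only the $\Gamma$-action on $A$. One has $A\boxtimes C(G)=A\rtimes_r\Gamma$ and $c_0(\Gamma)\boxtimes B=G\ltimes B$. For the spectral subspace $B_x$,
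\begin{equation}\label{braid}
B_x\,a\subset\operatorname{span}\{\text{entries of }\al_x(a)\}\,B_x .
\end{equation}
In particular $B^G$ commutes with $A$.

The categories $KK^{YD}$ and $KK^G$ are triangulated, and equivariantly semi-split extensions give exact triangles. The product $\boxtimes$ is associative. It induces bifunctors on these categories which preserve triangles and countable direct sums in each variable.

For YD-modules $K_1,L,K_2$, the half-braiding of $L$ gives a unitary YD-morphism $c:K_1\ot L\ot K_2\to L\ot K_1\ot K_2$. We call the equivariant normal homomorphism
\[j:B(K_1\ot K_2)\to B(K_1\ot L\ot K_2),\qquad j(T)=c^*(1_L\ot T)c,\]
the \emph{insertion} of $L$. Special cases are the maps $j_i:B(K_i)\to B(K_1\ot K_2)$. If $N_i\subset B(K_i)$ are unital YD-algebras, then $j_1(N_1)$ and $j_2(N_2)$ generate $N_2\boxtimes N_1$.

\section{Preliminaries on discrete quantum groups}

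\subsection{The central Haagerup property}

A $G$-invariant unit vector $\xi$ in a YD-module $H$ defines a function $\varphi$ on $\Irr$ by $(\xi^*\ot1)\sigma_x(1\ot\xi)=\varphi(x)1_x$. These functions correspond exactly to the central states on the Hopf $*$-algebra of $G$ \cite[Section 6]{DFY}.

\begin{dfn}
$\Gamma$ has the \emph{central Haagerup property} if the constant function $1$ is a pointwise limit of such functions $\varphi$ vanishing at infinity.
\end{dfn}

This is the Haagerup property of the category $\cC$ \cite{PV}, and also that of the Drinfeld double \cite[Theorem 6.4]{DKV}. For unimodular $\Gamma$ it is equivalent to the ordinary Haagerup property \cite{DFSW}. So it holds when $\Gamma$ is amenable and unimodular \cite{To,DFSW}.

\subsection{The assembly map}

By Baaj--Skandalis duality, the $G$-algebras are, up to equivariant Morita equivalence, the reduced crossed products by $\Gamma$. Arano and Skalski \cite[Section 5]{AS} show that each separable $G$-algebra $B$ lies in an exact triangle $P(B)\to B\to B'$, unique up to isomorphism, with the following properties.
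\begin{itemize}
\item $P(B)$ is in the localizing subcategory generated by the algebras $D\ot A$, where $D$ is a finite dimensional $G$-algebra and $A$ has the trivial action.
\item The two-sided crossed product $D\rtimes G\ltimes B'$ is $KK$-contractible for every finite dimensional right $G$-algebra $D$.
\end{itemize}
The \emph{assembly map} is $K_*(P(B))\to K_*(B)$. The case of trivial coefficients is $B=C(G)$.

The quantum group $\Gamma$ is \emph{torsion-free} if every finite dimensional ergodic $G$-algebra is equivariantly Morita equivalent to $\C$ \cite{Me}. Equivalently, every irreducible Q-system in $\cC$ is Morita trivial \cite{AD}. In that case the \emph{strong} conjecture says that the trivial actions generate $KK^G$ as a localizing subcategory.

\subsection{Bimodules and partial traces}

To handle torsion we use all irreducible Q-systems $Q$ in $\cC$, which we call \emph{colours}. The unit object is the colour $1$. The unitary bimodules between colours form a rigid $C^*$-$2$-category with simple units $1_Q$; see \cite{NY1,NY2}. We write $uv$ for the relative tensor product and $\Irr(Q,Q')$ for the irreducible $Q$-$Q'$-bimodules. Each $u$ has a conjugate $\bar u$, a dimension $d(u)$, and standard solutions $R:1\to\bar uu$ and $\bar R:1\to u\bar u$ of the conjugate equations.

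If $K$ is a YD-module, then $Ku=K\ot u$ is again a bimodule, the left action passing through $\sigma$. The half-braiding induces natural unitaries $\sigma_w:w(Ku)\to K(wu)$ for all bimodules $w$. By Schauenburg's theorem in its unitary form \cite{NY1,NY2}, $K\mapsto K1_Q$ is a monoidal equivalence from YD-modules onto the unitary half-braidings on ind-objects of $Q$-$Q$-bimodules. Put
\[M_Q(K)=\End(K1_Q),\qquad M(K)=M_1(K)=B(K)^G.\]

A bimodule morphism $T:Ku\to Kv$ gives morphisms
\[T\ot1_w:Kuw\to Kvw,\qquad \al_w(T)=\sigma_w(1\ot T)\sigma_w^*:Kwu\to Kwv.\]
Morphisms $1_K\ot t$ are called \emph{constants} and written $t$. We have $\al_w\al_{w'}=\al_{ww'}$, and $(t\ot1)\al_w(T)=\al_{w'}(T)(t\ot1)$ for $t:w\to w'$.

The normalized partial trace over a last factor $u$ is
\[\tr_u(W)=d(u)^{-1}(1\ot\bar R^*)(W\ot1_{\bar u})(1\ot\bar R).\]
For $W\ge0$ and constant $t:u'\to u$ it satisfies the standard inequalities \cite{LR}
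\begin{equation}\label{PP}
W\le d(u)^2\tr_u(W)\ot1,\qquad d(u')\tr_{u'}(t^*Wt)\le\|t\|^2d(u)\tr_u(W).
\end{equation}
For a $Q$-$Q'$-bimodule $u$, the map $E_u=\tr_u\circ\,\al_u:M_{Q'}(K)\to M_Q(K)$ is unital and completely positive. We have $E_uE_v=E_{uv}$, and $d(u)E_u$ is additive in $u$.

For $T\in\End(K\bar uw)$ put $\tilde E_u(T)=d(u)^{-1}(\bar R^*\ot1)\al_u(T)(\bar R\ot1)$. This map is also unital and completely positive, and naturality gives
\begin{equation}\label{tilde}
\tilde E_u(X\ot1)=E_u(X)\ot1,\qquad \tilde E_u\big(\al_{\bar u}(Z)\,T\,\al_{\bar u}(Z')\big)=Z\,\tilde E_u(T)\,Z'.
\end{equation}
In particular $E_u(X)\,\al_y(E_vX')=\tr_v\tilde E_u\big(X\al_{\bar uyv}(X')\big)$, so that
\begin{equation}\label{decay}
\|E_u(X)\,\al_y(E_vX')\|\le\|X\,\al_{\bar uyv}(X')\|.
\end{equation}
By Frobenius reciprocity, all components of $\bar uyv$ tend to infinity when the irreducible $y$ does.

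We measure invariance of a self-adjoint $F$ by the seminorm
\[\|F\|_x=\|\tr_x((\al_xF-F)^2)\|^{1/2}.\]
By (\ref{PP}), $\|F\|_x\le\|\al_xF-F\|\le d(x)\|F\|_x$. Moreover
\begin{equation}\label{var}
\tr_x((\al_xF-F)^2)=E_x(F^2)+F^2-\{E_xF,F\}.
\end{equation}

\subsection{Systems}

\begin{dfn}
A \emph{system} $\cS$ on $K$ is a family of closed subspaces $\cS(u,v)\subset\Hom(Ku,Kv)$ which contains the constants and is closed under composition, adjoints, $T\mapsto T\ot1_w$ and all $\al_w$. We put $\cS_Q=\cS(1_Q,1_Q)$. A \emph{morphism of systems} is a family of linear maps preserving the constants and these operations.
\end{dfn}

Systems are stable under the maps $E_u$, and morphisms commute with them. If $N\subset B(K)$ is a unital YD-algebra, the morphisms with entries in $N$ form a system. Indeed, relative tensor products are cut out of ordinary ones by constant projections.

Insertions, applied to entries, are morphisms of systems. By naturality they send $X\ot Y$ to $X\ot1\ot Y$ for $X\in M_Q(K_1)$ and $Y\in M_Q(K_2)$. Hence $E_u$ is local:
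\begin{equation}\label{local}
E_u(1\ot X\ot1)=1\ot E_u(X)\ot1 .
\end{equation}
On $K_1\ot K_2$, let $T=j_1(T_0)$ go from $u$ to $v$, and let $W=j_2(W_0)$. Then
\begin{equation}\label{inter}
(T\ot1)\,\al_u(W)=\al_v(W)\,(T\ot1),
\end{equation}
because both sides equal $\sigma_v(T_0\ot W_0)\sigma_u^*$, where $\sigma$ is the half-braiding of $K_2$.

\section{An analogue of proper orbits in the quantum case}

\subsection{Frames}

A \emph{type} is a pair $\tau=(Q,\cF)$, where $Q$ is a colour and $\cF\subset\Irr(Q,Q)$ is the finite set of irreducibles of a fusion subcategory. It plays the part of a finite stabilizer. Put $|\cF|=\sum_{y\in\cF}d(y)^2$. An element $X\in M_Q(K)$ is \emph{$\cF$-invariant} if $\al_y(X)=X\ot1$ for $y\in\cF$.

\begin{dfn}
A \emph{frame} of type $\tau$ is an $\cF$-invariant projection $e\in M_Q(K)$ with $e\,\al_y(e)=0$ for all irreducible $y\notin\cF$.
\end{dfn}

Right multiplication by $\cF$ partitions $\Irr(1,Q)$ into finite orbits. A \emph{weight} is a finitely supported function $\chi:\Irr(1,Q)\to[0,1]$ which is constant on orbits. Put
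\[E^\chi=\sum_m\chi(m)\,w_m\,E_m,\qquad w_m=d(m)^2/|\cF| .\]
We write $E^M$ when $\chi$ is the indicator function of $M$. Let $\osc_x\chi$ be the supremum of $|\chi(m)-\chi(m')|$ over all pairs with $m'\subset xm$.

Given $m_0$ and a finite set $\Lambda\subset\Irr$, there are weights with $\chi(m_0)=1$ and with $\osc_x\chi$ arbitrarily small for $x\in\Lambda$. To see this, take a slowly decreasing function of the distance to the orbit of $m_0$, in the locally finite graph given by left multiplication by $\Lambda\cup\bar\Lambda$.

\begin{lem}\label{frame}
Let $e$ be a frame and let $X,Y\in eM_Q(K)e$ be $\cF$-invariant.
\begin{itemize}
\item[(i)] $E^\chi(Y)E_m(X)=\chi(m)E_m(YX)$. Consequently $E^\chi(Y)E^{\chi'}(X)=E^{\chi\chi'}(YX)$, each $E^M$ is a $*$-homomorphism on such elements, and $\|E^\chi(X)\|\le\|X\|$.
\item[(ii)] If $X$ is a self-adjoint contraction, then $\|E^\chi(X)\|_x^2\le4\osc_x\chi$.
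\end{itemize}
\end{lem}

\begin{proof}
(i) For irreducible $y$ we have $\al_y(Y)e=1_\cF(y)Y$. So $\al_{\bar mm'}(Y)e=Y\ot p$, where $p$ projects $\bar mm'$ onto its part in $\cF$. Applying $\tr_{m'}$ gives
\[\al_{\bar m}(E_{m'}Y)\,e=\kappa_{mm'}Y,\qquad \kappa_{mm'}=\sum_{y\in\cF}\frac{d(y)\dim\Hom(m',my)}{d(m)d(m')}.\]
The number $\kappa_{mm'}$ vanishes unless $m'$ is in the orbit of $m$, and $\sum_{m'}w_{m'}\kappa_{mm'}=1$. Hence $\al_{\bar m}(E^\chi Y)X=\chi(m)YX$. Now apply $\tilde E_m$ and (\ref{tilde}).

(ii) Let $S=E^\chi(X)$. By Frobenius reciprocity $E_xE^\chi=\sum_m\chi'(m)w_mE_m$, where $\chi'(m)$ is a convex combination of the values of $\chi$ on the components of $\bar xm$. Since $-e\le X\le e$ and $\|E^M(e)\|\le1$ for all $M$, we get $\|E_xS-S\|\le\osc_x\chi$. The same argument for $S^2=E^{\chi^2}(X^2)$ gives $\|E_x(S^2)-S^2\|\le2\osc_x\chi$. Conclude by (\ref{var}).
\end{proof}

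\subsection{Proper discrete algebras}

The second condition in the next definition is of the same kind as the properness condition A1 of \cite{GK}.

\begin{dfn}
A YD-algebra $A$ is \emph{proper discrete} if it has a countable approximate unit of $G$-invariant projections $p$ such that $pA$ is finite dimensional and $p\,\al_x(p)=0$ for all but finitely many $x\in\Irr$.
\end{dfn}

This class is closed under $\boxtimes$. For $A_2\boxtimes A_1$ use the projections $p_2p_1$, and note that $p_2p_1A_2A_1=p_2A_2\,p_1A_1$.

Let $\tau=(Q,\cF)$ be a type. The function $1_\cF$ on $\Irr(Q,Q)$ is positive definite \cite{PV}, so it is a coefficient of a unitary half-braiding \cite[Section 4.2]{NY1}. By Schauenburg's theorem there are a YD-module $H_\tau$ and an isometry $\zeta:1_Q\to H_\tau1_Q$ with $\zeta^*\al_y(\zeta)=1_\cF(y)$. Thus $\zeta$ is $\cF$-invariant and $e_\tau=\zeta\zeta^*$ is a frame of finite rank. The entries of the operators $\al_m(e_\tau)$, $m\in\Irr(1,Q)$, generate a YD-algebra $A_\tau\subset\mathcal K(H_\tau)$. Taking $m=Q$ shows that it contains the entries of $e_\tau$.

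\begin{prop}\label{orbit}
$A_\tau$ is proper discrete.
\end{prop}

\begin{proof}
By Lemma \ref{frame}, $p_M=E^M(e_\tau)$ is a finite rank projection in $A_\tau^G$, and $p_ME_m(e_\tau)=1_M(m)E_m(e_\tau)$. By (\ref{PP}) it follows that $p_M\al_m(e_\tau)=1_M(m)\al_m(e_\tau)$. So the $p_M$ are central and form an approximate unit. The remaining condition follows from (\ref{decay}).
\end{proof}

\begin{lem}\label{corner}
Let $A$ be proper discrete and let $B$ be an ergodic $G$-algebra. Then the corners $p(A\boxtimes B)p$ are finite dimensional.
\end{lem}

\begin{proof}
Since $pA$ is finite dimensional, some projection $p'$ of the approximate unit acts on it as the identity from the right. Then $pAB_xp=pA\,p'B_xp'\,p$. By (\ref{braid}) this is zero for all but finitely many $x$. Each $B_x$ is finite dimensional \cite{Bo}.
\end{proof}

\subsection{Markers}

Exact frames need not exist on the modules we shall use. We obtain asymptotic ones by a majority vote. For a positive contraction $h\in M_Q(K)$, let $h_1,\dots,h_n$ be its copies on $K^{\ot n}$ and put
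\[P_n(h)=1\big[\tfrac1n(h_1+\dots+h_n)\ge0.6\big].\]

\begin{lem}\label{amp}
If $\|h\,\al_y(h)\|\le\eta\le1/100$, then $\|P_n(h)\,\al_y(P_n(h))\|\le\big(4(100\eta)^{1/9}\big)^n$.
\end{lem}

\begin{proof}
The projection $e=1[h\ge0.1]$ satisfies $\|(e\ot1)\sigma_y(1\ot e)\|\le100\eta$. For $I\subset\{1,\dots,n\}$ let $e_I=\prod_{i\in I}e_i\prod_{i\notin I}(1-e_i)$. Since $h\le0.1+0.9e$, we have $P_n(h)\le\sum_{|I|\ge5n/9}e_I$.

The operator $(e_I\ot1)\sigma_y(1\ot e_J)$ is a product of $n$ contractions, one for each tensor factor. Those indexed by $I\cap J$ have norm at most $100\eta$. There are at most $4^n$ pairs $(I,J)$, and each has $|I\cap J|\ge n/9$.
\end{proof}

\begin{dfn}
A \emph{marker} of type $(Q,\cF)$ is an $\cF$-invariant positive contraction $h\in M_Q(K)$ such that $\|P_n(h)\,\al_y(P_n(h))\|\le2^{-n}$ for all $n$ and all irreducible $y\notin\cF$.
\end{dfn}

By the lemma, an $\cF$-invariant positive contraction is a marker as soon as
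\begin{equation}\label{crit}
\|h\,\al_y(h)\|\le\eta_0:=10^{-2}8^{-9}\qquad\text{for all irreducible }y\notin\cF .
\end{equation}
The average of the copies of a marker on a tensor power is a marker. Insertions take markers to markers.

\section{The construction of an almost invariant odd unitary}

Fix a YD-module $H$ and a $G$-invariant unit vector $\xi\in H$ whose function $\varphi$ vanishes at infinity. Let $\phi:[0,1]\to[0,1]$ be $0$ on $[0,0.8]$, $1$ on $[0.9,1]$ and linear in between. Put $\psi(t)=\max(t-0.6,0)$.

\subsection{Sites and chains}

A \emph{site} is a YD-module $K$ of one of the following two kinds. It comes with a unital YD-algebra $N(K)\subset B(K)$ and an invariant grading operator $\gamma\in N(K)$.

\medskip
\emph{The Fock site.} Let $\Phi=\bigoplus_{n\ge0}H^{\ot n}$ and $K_\xi=\Phi\oplus\Phi$, with $\gamma=(-1)^n\oplus(-1)^{n+1}$. Let $\ell$ be the odd isometry $\eta\mapsto\eta\ot\xi$ on both summands, and put $a=\ell\ell^*$. Let $N(K_\xi)$ be the YD-algebra generated by $\ell$ and $\gamma$. From $\ell^*\al_x(\ell)=\varphi(x)$ we get
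\begin{equation}\label{fock}
\|\al_x(\ell)-\ell\|^2\le2|1-\varphi(x)|,\qquad\|a\,\al_x(a)\|=|\varphi(x)| .
\end{equation}

\emph{The site of a type $\tau=(Q,\cF)$.} Let $K_\tau=\C\oplus(H_\tau\ot\ell^2(\mathbb N)\ot\C^2)$, with $\gamma=1\oplus\operatorname{diag}(1,-1)$. With $\mathcal T$ the Toeplitz algebra, put
\[B_\tau=\mathcal K(K_\tau)+A_\tau\ot\mathcal T\ot M_2(\C),\qquad N(K_\tau)=B_\tau+1\ot1\ot M_2(\C).\]
Define a unitary $w$ from the even part $1_Q\oplus(H_\tau1_Q\ot\ell^2)$ onto the odd part $H_\tau1_Q\ot\ell^2$. On the first summand it is $\zeta\ot\delta_0$, and on the second it is $e_\tau\ot\text{shift}+(1-e_\tau)\ot1$. Then
\[s=w+w^*\in M_Q(K_\tau)\]
is an odd, $\cF$-invariant, self-adjoint unitary with entries in $N(K_\tau)$.

\medskip
A \emph{chain} $L$ is a finite tensor product of sites, with the product grading $\gamma$. Its algebra $N(L)\subset B(L)$ is the braided tensor product of the algebras of its sites. A homogeneous operator $X$ on an interval of a chain acts on the whole chain as $1\ot X\ot1$ if it is even, and as $\gamma\ot X\ot1$ if it is odd. We then say that it is \emph{supported} in that interval. We shall use three facts repeatedly.
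\begin{itemize}
\item Operators of the same colour with disjoint supports commute in the graded sense.
\item The maps $E_u$ preserve parity and, by (\ref{local}), supports.
\item If $X$ is supported to the left of $Z$, then $X\ot1$ and $\al_u(Z)$ commute in the graded sense.
\end{itemize}

A chain $L'$ is \emph{built from} $L$ if it is a tensor product of $N\ge1$ copies of $L$ and of some sites $K_\tau$. For $X\in M_Q(L)$, let $\av X$ be the average of its $N$ copies $1\ot X\ot1$. For a state $\omega$ of $M(L')$, the notation $\omega\av X$ always means that $X$ is averaged over the chain on which $\omega$ lives. For odd self-adjoint $F\in M(L)$, the \emph{normalized sum} is $D=N^{-1/2}\sum_iF_i$, where the $F_i$ are its anticommuting copies.

\begin{lem}\label{pyth}
$D^2=\av{F^2}$ and $\|D\|_x\le\|F\|_x$.
\end{lem}

\begin{proof}
For $i\ne j$, both $F_i$ and $E_x(F_i)$ anticommute with $F_j$. This gives the first claim. It also shows that the right side of (\ref{var}) for $D$ is the average of the same expression for $F$.
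\end{proof}

\subsection{Existence of markers}

Let $K=\bigoplus_{n\ge1}K_\xi^{\ot n}$, and let $b\in M(K)$ equal $\av a$ on each summand. Let $\cR$ be the system on $K$ generated by $b$. Let $\cS$ be the system on $K^{\ot3}$ generated by the three copies $b_1,b_2,b_3$, with the insertions $j_1,j_2,j_3:\cR\to\cS$. For a positive contraction $h\in\cR_Q$, for $m\in\Irr(1,Q)$ and for a state $\rho$ of $\cS_1$, put
\[V(h)=\frac16\sum_{i<k}(j_ih-j_kh)^2,\qquad
\Psi_{h,m}(\rho)=\frac13\sum_i\rho E_m\big(j_i\phi(h)^4\big)-40\big(\rho E_mV(h)\big)^{1/2}.\]
Call $\rho$ \emph{concentrated} if $\frac13\sum_i\rho(b_i)\ge0.8$.

\begin{lem}\label{regular}
Let $\rho$ be concentrated, with $\rho E_xV(b)=0$ for all $x\in\Irr$. Then there are a type $(Q,\cF)$, an $\cF$-invariant positive contraction $h\in\cR_Q$ satisfying (\ref{crit}), and $m\in\Irr(1,Q)$, such that $\Psi_{h,m}(\rho)>0$.
\end{lem}

\begin{proof}
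\emph{Step 1: a braided commutative quotient.} Let $\cJ(u,v)$ consist of those $T\in\cS(u,v)$ with $\rho E_m\tr_u(T^*T)=0$ for all $m$. This is a closed left ideal. It is stable under $T\mapsto T\ot1$ and under $\al_w$, because $\tr_{wu}\al_w=E_w\tr_u$. By (\ref{PP}) it is stable under right multiplication by constants. It contains the differences $b_i-b_k$.

Suppose that $T\in\cS(u,v)$ comes from tensor factors to the left of those of $W$. The conjugate equations and (\ref{inter}) give, whenever the products are defined,
\begin{align}
TW&=(1\ot R_u^*)\,\al_{v\bar u}(W)\,(T\ot1)\,(\bar R_u\ot1),\label{move1}\\
WT&=(\bar R_v^*\ot1)\,(T\ot1)\,\al_{u\bar v}(W)\,(1\ot R_v).\label{move2}
\end{align}
Let $\cS^{12}$ and $\cS^3$ be the systems generated by $b_1,b_2$ and by $b_3$. The first is the closed span of words in constants and in letters $Y_i=\al_w(b_i)\ot1$, $i=1,2$.

If $W\in\cS^3$, we may rewrite $Y_iW$ by (\ref{move1}) and then replace $Y_i$ by $Y_3$ modulo $\cJ$. By induction, every word lies in $\cS^3+\cJ$. Formula (\ref{move1}) also shows that $(\cS^{12}\cap\cJ)\,\cS^3\subset\cJ$. So $\cS^{12}\cap\cJ$ is a two-sided ideal of $\cS^{12}$. It contains $b_1-b_2$, and hence $j_1T-j_2T$ for all $T\in\cR$. The mirror argument with (\ref{move2}) gives $j_2T-j_3T\in\cJ$. In particular
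\begin{equation}\label{Vzero}
\rho E_mV(h)=0\qquad\text{for all }h\text{ and }m .
\end{equation}
The quotient $\cZ=\cR/j_1^{-1}(\cJ)$ inherits all the operations of a system. Since $j_1$ and $j_2$ agree modulo $\cJ$, relation (\ref{inter}) holds for \emph{all} morphisms $T,W$ of $\cZ$.

\medskip
\emph{Step 2: the colour.} By (\ref{inter}), the algebra $\cZ_1$ is commutative, and $X\ot1$ commutes with all morphisms when $X\in\cZ_1$. The state $\rho j_1$ is a measure on the spectrum of $\cZ_1$. Choose a character $z$ in its support with $z(b)\ge0.8$. Let $c=f(b)$, where $f$ is continuous, $0\le f\le1_{[0.6,1]}$, and $f=1$ on $[0.8,1]$. Then $z(c)=1$. By (\ref{fock}) and Lemma \ref{amp}, $\|c\,\al_x(c)\|\to0$ as $x\to\infty$.

Divide the spaces $\cZ(x,x')$, $x,x'\in\cC$, by the ideal generated by $\ker z$, and add subobjects. This gives a right $\cC$-module $C^*$-category generated by a simple object. Its endomorphism algebras are finite dimensional by (\ref{PP}).

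If $T\in\cZ(1,x)$ has nonzero image, then $c\,\al_x(c)\,T=Tc^2$ by (\ref{inter}), so $\|c\,\al_x(c)\|\ge1$. This happens for only finitely many $x\in\Irr$, which means that the module category is proper. By \cite[Theorem A.1]{NY3}, an indecomposable semisimple proper module category is unitarily equivalent to the category of left modules over a colour $Q$. Let $n\in\Irr(Q,1)$ correspond to the generator, and put $m=\bar n$. We obtain a $*$-functor
\[\Theta:\cZ(u,v)\to\Hom(nu,nv),\]
surjective on morphisms, compatible with constants and with $T\mapsto T\ot1$, and equal to $z$ on $\cZ_1$. It is first defined for $u,v\in\cC$. It extends with the same properties to right $Q$-modules $u,v$, because the $Q$-linear morphisms are the range of an averaging projection built from these operations.

\medskip
\emph{Step 3: the stabilizer.} Let $h\in\cR_Q$ and $y\in\Irr(Q,Q)$. By (\ref{inter}) and surjectivity, $\Theta\al_{my}(h)$ commutes with $\End(nm)\ot1_y$. So it restricts to the subobject $1_Qy\subset nmy$, where it is a scalar $z_y(h)$. Each $z_y$ is a character of $\cR_Q$. Write $z_Q$ for the one belonging to $1_Q$. Taking partial traces and using (\ref{PP}), we find
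\begin{equation}\label{zy}
z_y=z_QE_y,\qquad z(E_mh)\ge d(m)^{-2}z_Q(h)\quad\text{for }h\ge0 .
\end{equation}

Let $\cF=\{y:z_y=z_Q\}$. Since characters are pure states, $\cF$ is closed under taking components of products. If $y\in\cF$, the character $z_{\bar y}=z_QE_{y\bar y}$ dominates a positive multiple of $z_Q$, so $\bar y\in\cF$.

Put $g_0=E_n(c)$. We have $\al_{mn}(c)\ge cp$, where $p$ is the projection onto $1\subset mn$. The conjugate equations therefore give $z_Q(g_0)\ge d(m)^{-2}$. By (\ref{decay}), $\|g_0\,\al_y(g_0)\|\to0$ as $y\to\infty$. For $y\in\cF$ this norm is at least $z_Q(g_0E_yg_0)=z_Q(g_0)^2$. So $\cF$ is finite, and $(Q,\cF)$ is a type.

\medskip
\emph{Step 4: the marker.} The map $\Av=|\cF|^{-1}\sum_{y\in\cF}d(y)^2E_y$ is faithful, and $E_y\Av=\Av=\Av E_y$ for $y\in\cF$. If $X=\Av X$ is self-adjoint, then $\Av$ annihilates the positive element (\ref{var}) formed with $X$ and $y\in\cF$. Hence the range of $\Av$ is $\cF$-invariant.

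Put $g=\min\big(1,\Av(g_0)/z_Q(g_0)\big)$. Then $z_Q(g)=1$, and by (\ref{decay}) the set
\[Y=\{y\notin\cF:\|g\,\al_y(g)\|>\eta_0\}\]
is finite. No component $y'$ of a product in $Y\cF$ belongs to $\cF$. So there is a positive contraction $k\in\cR_Q$ with $z_Q(k)=1$ and $z_{y'}(k)=0$ for all such $y'$. For $t>0$ put
\[h_0=g\Av(k)g,\qquad q=\Av\sum_{y\in Y}h_0E_y(h_0^2)h_0,\qquad h=h_0(1+tq)^{-1}h_0 .\]
Then $h$ is an $\cF$-invariant positive contraction. Since $z_Q(h_0)=1$ and $z_y(h_0)=0$ for $y\in Y$, we have $z_Q(q)=0$ and $z_Q(h)=1$.

For $y\notin Y\cup\cF$ we have $\|h\,\al_y(h)\|\le\|g\,\al_y(g)\|\le\eta_0$. For $y\in Y$, (\ref{PP}) gives $h_0\al_y(h_0^2)h_0\le d(y)^2|\cF|\,q$, whence
\[\|h\,\al_y(h)\|^2\le\|(1+tq)^{-1}h_0\,\al_y(h_0)\|^2\le d(y)^2|\cF|/t .\]
So (\ref{crit}) holds for large $t$.

Finally, $E_m(\phi(h)^4)$ is a nonnegative continuous function on the spectrum of $\cZ_1$. By (\ref{zy}) it is positive at the point $z$ of the support of $\rho j_1$. Together with (\ref{Vzero}), this gives $\Psi_{h,m}(\rho)>0$.
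\end{proof}

\begin{prop}\label{cover}
There are $\theta>0$, a finite set $\Lambda_0\subset\Irr$, and pairs $(h_1,m_1),\dots,(h_l,m_l)$ as in Lemma \ref{regular}, with the following property. Every concentrated state $\rho$ with $\sum_{x\in\Lambda_0}\rho E_xV(b)\le\theta$ satisfies $\Psi_{h_i,m_i}(\rho)\ge\theta$ for some $i$.
\end{prop}

\begin{proof}
The concentrated states form a weak$^*$ compact set. By the lemma, at each of its points one of the continuous functions $\Psi_{h,m}$ or $\rho\mapsto\rho E_xV(b)$ is positive. Choose finitely many of these functions whose maximum is everywhere positive, and take $\theta$ below the minimum of that maximum.
\end{proof}

\subsection{The perturbation attached to a marker}

Let $L$ be a chain and let $F\in N(L)^G$ be odd and self-adjoint. Let $h$ be an even marker of type $\tau=(Q,\cF)$ with entries in $N(L)$. Fix a weight $\chi$ with support $M$, and an integer $r\ge2$. For $n\ge1$ consider
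\[L'=\underbrace{L^{\ot(r-1)n}}_{I'}\ot K_\tau\ot\underbrace{L^{\ot n}}_{I}\ot\underbrace{L^{\ot n}}_{J}\ot\underbrace{L^{\ot(r-1)n}}_{J'} .\]
Write $h_B$ for the average of $h$ over an interval $B$, and $h'$ for its average over $L'$. Let $D$ be the normalized sum of $F$ on $L'$. Define
\[X=s\,\phi(h_I)\phi(h_J),\qquad S=E^\chi(X),\qquad\Delta=E^M\big(\av{\psi(h)^2}-\psi(h')^2\big).\]
Then $S\in N(L')^G$ is odd and self-adjoint. By convexity, $\Delta\ge0$.

For an ordinary group and $Q=1$, the anticommutator $\{D,S\}$ tends to zero as $n\to\infty$. In general we can only bound it in terms of $\Delta$. What matters is that the coefficient of $\omega(\Delta)^{1/2}$ below is small.

\begin{lem}\label{step}
There is an absolute constant $C$ such that, as $n\to\infty$ and uniformly in the states $\omega$ of $M(L')$:
\begin{itemize}
\item[(i)] $\|S\|\le1+o(1)$ and $\|S\|_x^2\le4\osc_x\chi+o(1)$;
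\item[(ii)] if $\chi(m)=1$, then $\omega(S^2)\ge w_m\,\omega E_m(\phi(h')^4)-C\big(w_mr\,\omega(\Delta)\big)^{1/2}-o(1)$;
\item[(iii)] $|\omega(\{D,S\})|\le C\|F\|\,r^{-1/2}\big(\omega(\Delta)^{1/2}+r\,\omega(\Delta)\big)+o(1)$.
\end{itemize}
\end{lem}

\begin{proof}
We compute with bounded sequences indexed by $n$, modulo sequences tending to zero in norm, and omit the terms $o(1)$. The letter $C$ denotes various absolute constants. For $B\in\{I',I,J,J'\}$ and $t\ge0.6$, the projection $P_B^t=1[h_B\ge t]$ is then a frame, and the proof of Lemma \ref{frame} applies to it unchanged. These projections commute with each other and with $X$. Also $X=XP_I^{0.8}=XP_J^{0.8}$. This proves (i).

Put $\mu=\omega E^M$, $\delta=\omega(\Delta)$ and $\psi_B=\psi(h_B)$. For fixed $t$, the function
\[u\mapsto\psi(u)^2-\psi(t)^2-2\psi(t)(u-t)\]
is convex and is at least $(\psi(u)-\psi(t))^2$. Apply it to the commuting copies of $h$, with $t=h'$. If $B$ contains a proportion $\beta$ of these copies, we get $\beta\,\mu\big((\psi_B-\psi(h'))^2\big)\le\delta$. The proportion is $1/2r$ for $I$ and $J$, and at least $1/4$ for $I'$ and $J'$. Hence
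\begin{equation}\label{jensen}
\mu\big((\psi_{I'}-\psi_{J'})^2\big)\le C\delta,\qquad
\mu\big((\psi_I-\psi_{I'})^2+(\psi_J-\psi_{J'})^2\big)\le Cr\delta .
\end{equation}

For (ii), note that $S^2=E^{\chi^2}(X^2)\ge w_mE_m(X^2)$ and
\[|X^2-\phi(h')^4|\le20|\psi_I-\psi(h')|+20|\psi_J-\psi(h')| .\]
Now apply the Cauchy--Schwarz inequality to the state $\omega E_m$, which satisfies $w_m\,\omega E_m\le\mu$.

We turn to (iii). By locality, $S$ anticommutes with the copies of $F$ in $I'$ and $J'$. So $\{D,S\}=(2r)^{-1/2}\{D_I+D_J,S\}$, where $D_I,D_J$ are the normalized sums over $I,J$. Their norms are at most $\|F\|$. Let $Z$ be one of them, and put
\[(B,B',B'')=(I,I',J')\ \text{ if }Z=D_J,\qquad(B,B',B'')=(J,J',I')\ \text{ if }Z=D_I .\]
Split $X=X_1+X_2+X_3$ with
\[X_1=X(1-P_{B'}^{0.7}),\qquad X_2=XP_{B'}^{0.7}(1-P_{B''}^{0.65}),\qquad X_3=XP_{B'}^{0.7}P_{B''}^{0.65},\]
and put $S_i=E^\chi(X_i)$.

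\medskip
\emph{First term.} Let $q=P_B^{0.8}(1-P_{B'}^{0.7})$, so that $q\le100(\psi_B-\psi_{B'})^2$. The projection $\Pi=E^M(q)$ is even and supported in an interval disjoint from the support of $Z$. So it commutes with $Z$. By Lemma \ref{frame}, $S_1=\Pi S_1\Pi$. Therefore
\[|\omega(\{S_1,Z\})|\le2\|F\|\,\omega(\Pi)\le C\|F\|\,r\delta .\]

\emph{Second term.} Since $X_2^2\le400(\psi_{I'}-\psi_{J'})^2$, we have
\[|\omega(\{S_2,Z\})|\le2\|F\|\,\omega(S_2^2)^{1/2}\le C\|F\|\,\delta^{1/2}.\]

\emph{Third term.} Put $p=P_{I'}^{0.65}$ and $f=P_{J'}^{0.6}$. Then $X_3=pfX_3$ and $p(1-f)\le400(\psi_{I'}-\psi_{J'})^2$. For $m\in M$ let $\tilde Z=\al_{\bar m}(Z)$. We claim that
\begin{equation}\label{screen}
\{X_3,f\tilde Zf\}=0 .
\end{equation}

To prove this, let $\tilde F=\al_{\bar m}(F_i)$, where $F_i$ is one of the $n$ copies occurring in $Z$. Then $f\tilde Ff$ anticommutes with $s$ and commutes with the copies of $h$ to the left of $F_i$. Let $Y$ be a copy of $h$ to the right of $F_i$, or a spectral projection of $h_{J'}$. With $R:1_Q\to\bar mm$ and $T=(\tilde F\ot1_m)R$, relation (\ref{inter}) gives
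\[\big([f\tilde Ff,Y]\ot1_m\big)R=\big(f\,\al_{\bar mm}(fY)-Yf\,\al_{\bar mm}(f)\big)\,T .\]
On a component $y\subset\bar mm$ lying in $\cF$, the bracket on the right is zero, since $f$ and $Y$ are $\cF$-invariant and commute. On any other component its norm is at most $2\|f\,\al_y(f)\|\le2^{1-n}$. By the conjugate equations,
\[\|[f\tilde Ff,Y]\|\le2^{1-n}d(m)\|F\| .\]
So, up to exponentially small errors, $f\tilde Ff$ commutes with the spectral projections of $h_{J'}$ and with all copies of $h$ except one. Summing over $i$, the commutators of $f\tilde Zf$ with $h_I$ and $h_J$ are $O(n^{-1/2})$. As $\phi$ is continuous, (\ref{screen}) follows.

Now $\{E_m(X_3),Z\}=\tilde E_m(\{X_3,\tilde Z\})$ by (\ref{tilde}). Since $p$ commutes with $\tilde Z$, (\ref{screen}) shows that $\{X_3,\tilde Z\}$ is the sum of $X_3\tilde Z\,p(1-f)$ and its adjoint. Apply Cauchy--Schwarz to the positive functional $\sum_m\chi(m)w_m\,\omega\tilde E_m$. Since $\mu(p)\le1$, we obtain
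\[|\omega(\{S_3,Z\})|\le2\|F\|\,\mu(p)^{1/2}\mu\big(p(1-f)\big)^{1/2}\le C\|F\|\,\delta^{1/2}.\]
Adding the three terms gives (iii).
\end{proof}

The operators $\Delta$ telescope when this construction is repeated. This lets us make the total error arbitrarily small.

\begin{prop}\label{iterate}
Let $L,F,h$ be as above. Let $m\in\Irr(1,Q)$, let $\lambda,\varepsilon>0$, and let $\Lambda\subset\Irr$ be finite. There are chains $L_0,\dots,L_k$, each built from the preceding one and $L_0$ from $L$, and an odd self-adjoint $F'\in N(L_k)^G$, such that $\|F'\|_x\le\|F\|_x+\varepsilon$ for $x\in\Lambda$ and
\[\omega(F'^2)\ \ge\ \omega\av{F^2}+\lambda\min_t\,\omega\av{E_m(\phi(h^{(t)})^4)}-\varepsilon\]
for all states $\omega$ of $M(L_k)$. Here $h^{(t)}$ is the average of $h$ over $L_t$.
\end{prop}

\begin{proof}
Put $\kappa=(\lambda/w_m)^{1/2}$, let $r$ be large, and put $k=r^2$. Choose a weight with $\chi(m)=1$ and $2\kappa r(\osc_x\chi)^{1/2}<\varepsilon/2$ for $x\in\Lambda$. Let $L_0=L^{\ot n}$, with $n$ so large that $\|E^M(\psi(h^{(0)})^2)\|\le1$. This is possible by Lemma \ref{frame}, since $\psi(h^{(0)})^2\le0.16\,P_n(h)$. Let $F_0$ be the normalized sum of $F$ on $L_0$.

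Given $L_t$ and $F_t$, apply Lemma \ref{step} to $(L_t,F_t,h^{(t)})$. This gives $L_{t+1}$ and operators $D_t,S_t,\Delta_t$. Put
\[F_{t+1}=D_t+\kappa r^{-1}S_t,\qquad F'=F_k .\]
We choose $n$ at each of the $k$ steps so large that the terms $o(1)$ contribute less than $\min(1,\varepsilon/2)$ in total to each estimate below. The bound on $\|F'\|_x$ then follows from Lemmas \ref{pyth} and \ref{step}(i).

Let $l\le k$ and let $\omega$ be a state of $M(L_l)$. Then
\begin{equation}\label{tele}
\omega(F_l^2)=\omega\av{F^2}+\frac{\kappa^2}k\sum_{t<l}\omega\av{S_t^2}+\frac\kappa r\sum_{t<l}\omega\av{\{D_t,S_t\}} .
\end{equation}
The numbers
\[\delta_t=\omega\av{\Delta_t}=\omega\av{E^M(\psi(h^{(t)})^2)}-\omega\av{E^M(\psi(h^{(t+1)})^2)}\]
are nonnegative, with sum at most $1$. Hence $\sum_t\delta_t^{1/2}\le r$.

Let $\beta=\max_t\|F_t\|$. By Lemma \ref{step}(iii), the last term of (\ref{tele}) has modulus at most $2C\kappa\beta r^{-1/2}$, apart from the terms $o(1)$. Taking the supremum over $\omega$ and $l$ gives
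\[\beta^2\le\|F\|^2+\kappa^2+2C\kappa\beta+1 .\]
So $\beta$ is bounded independently of $r$. By Lemma \ref{step}(ii), the middle term of (\ref{tele}) for $l=k$ is at least
\[\lambda\min_t\,\omega\av{E_m(\phi(h^{(t)})^4)}-C\kappa^2w_m^{1/2}r^{-1/2},\]
again apart from the terms $o(1)$. For large $r$ the two errors of order $r^{-1/2}$ add up to less than $\varepsilon/2$.
\end{proof}

\subsection{The odd unitary}

\begin{thm}\label{unitary}
Suppose that $\Gamma$ has the central Haagerup property. For every finite $\Lambda\subset\Irr$ and every $\varepsilon>0$ there are a chain $L$ and an odd self-adjoint unitary $u\in N(L)^G$ with $\|\al_x(u)-u\|<\varepsilon$ for $x\in\Lambda$.
\end{thm}

\begin{proof}
By (\ref{fock}) we can choose $\xi$ so that $F^{(0)}=\ell+\ell^*$ satisfies $10\,d(x)\|F^{(0)}\|_x<\varepsilon$ for $x\in\Lambda$. Take $\theta$, $\Lambda_0$ and $(h_i,m_i)_{i\le l}$ from Proposition \ref{cover}. Fix a positive integer $P\ge3|\Lambda_0|/(2\theta)$.

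We construct chains $L^{(p)}$ and operators $F^{(p)}$ for $p\le P$, starting from $L^{(0)}=K_\xi$. Suppose that $L^{(p-1)}$ contains $n$ Fock sites. Restrict $\cR$ to the summand $K_\xi^{\ot n}$ of $K$ and insert the other sites. This gives a morphism of systems $h\mapsto\hat h$ with $\hat b=\av a$. Each $\hat h_i$ is an even marker with entries in $N(L^{(p-1)})$.

Apply Proposition \ref{iterate} $l$ times in succession, starting from $F^{(p-1)}$, with $\lambda=1/\theta$ and an error $\varepsilon'$. At the $i$-th application use $m_i$ and the average of $\hat h_i$ over the current chain. The result is $(L^{(p)},F^{(p)})$.

Put $L=L^{(P)}$ and $F=F^{(P)}$. We take $\varepsilon'$ so small that $Pl\varepsilon'\le10^{-3}$ and $10\,d(x)\|F\|_x<\varepsilon$ for $x\in\Lambda$. We claim that $F^2\ge1/100$. Let $\omega$ be a state of $M(L)$.

Suppose first that $\omega\av a<0.8$. Since $\ell$ is an isometry, the triangle inequality in the GNS space gives $\omega\av{(F^{(0)})^2}\ge(1-\sqrt{0.8})^2>0.011$. Each application of Proposition \ref{iterate} loses at most $\varepsilon'$. So $\omega(F^2)\ge1/100$.

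Suppose now that $\omega\av a\ge0.8$. Each choice of three of the $N\ge4$ copies of $L^{(p-1)}$ in $L^{(p)}$ defines a morphism on $\cS$, by restriction and insertion as above. Composing with $\omega\av{\cdot}$ gives a state of $\cS_1$. The average $\rho_p$ of these states is concentrated. If $h\in\cR_Q$ is a positive contraction and $h'$ is the average of $\hat h$ over $L^{(p)}$, then
\begin{equation}\label{variance}
\rho_pE_mV(h)=\frac N{N-1}\Big(\omega\av{E_m(\hat h^2)}-\omega\av{E_m(h'^2)}\Big).
\end{equation}
For $h=b$ the brackets telescope in $p$, so $\sum_p\rho_pE_xV(b)\le3/2$ for every $x$. Hence some $p$ satisfies $\sum_{x\in\Lambda_0}\rho_pE_xV(b)\le\theta$. By Proposition \ref{cover}, $\Psi_{h_i,m_i}(\rho_p)\ge\theta$ for some $i$.

Let $h''$ be the average of $\hat h_i$ over any of the chains between $L^{(p-1)}$ and $L^{(p)}$. The mean square deviation of the copies of $\hat h_i$ from $h''$, computed with $\omega E_{m_i}$, is at most the bracket in (\ref{variance}). Since $\phi^4$ is $40$-Lipschitz,
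\[\omega\av{E_{m_i}(\phi(h'')^4)}\ \ge\ \Psi_{h_i,m_i}(\rho_p)\ \ge\ \theta .\]
So the $i$-th application in round $p$ gains at least $\lambda\theta=1$, and $\omega(F^2)\ge1-10^{-3}$. This proves the claim.

Put $u=F|F|^{-1}=\frac1\pi\,{\rm p.v.}\int_{\mathbb R}(F+it)^{-1}dt$. The resolvent identity gives
\[\|\al_x(u)-u\|\le10\|\al_xF-F\|\le10\,d(x)\|F\|_x<\varepsilon .\qedhere\]
\end{proof}

\section{Proof of the conjecture}

\subsection{The main theorem}

Let $\cP$ be the localizing subcategory of $KK^{YD}$ generated by the proper discrete algebras $A_{\tau_1}\boxtimes\dots\boxtimes A_{\tau_k}$, $k\ge1$. It is closed under $\boxtimes$. Call $\iota\in KK^{YD}(\C,N)$ \emph{good} if there is a morphism $\rho:N\to B$ such that the cone of $\rho\iota$ lies in $\cP$. Such a $B$ is an extension of $\C$ by an object of $\cP$, so tensoring with $B$ preserves $\cP$. It follows that exterior products of good classes are good.

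\begin{lem}\label{good}
For every chain $L$, the class $[\gamma]=[\frac{1+\gamma}2]-[\frac{1-\gamma}2]\in KK^{YD}(\C,N(L))$ is good.
\end{lem}

\begin{proof}
The class is the exterior product of the classes of the sites. So it suffices to treat one site.

Represent $N(K_\xi)$ on $\Phi$ through the first summand, and on $H\ot\Phi$ through $1_H$ tensored with the second. Both representations are equivariant. The inclusion $H\ot\Phi\to\Phi$ is an equivariant isometry whose cokernel is the vacuum line. It intertwines $\gamma$ and $\ell$, and it intertwines $\ell^*$ up to rank one. So it defines $\rho\in KK^{YD}(N(K_\xi),\C)$ with $\rho[\gamma]=1$.

For $K_\tau$, the two diagonal projections of $M_2(\C)$ cancel. So $[\gamma]$ is the class of the invariant rank one projection onto the summand $\C$, which lies in $B_\tau$. The algebra $N(K_\tau)$ is either $B_\tau$ or a split extension of $M_2(\C)$ by $B_\tau$. In both cases the inclusion of $B_\tau$ has a left inverse $\rho$ in $KK^{YD}$. Then $\rho[\gamma]$ is the composite $\C\simeq\mathcal K(K_\tau)\subset B_\tau$. Its cone is $A_\tau\ot C(\mathbb T)\ot M_2(\C)\in\cP$, because Toeplitz operators provide an equivariant completely positive section.
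\end{proof}

\begin{thm}\label{main}
If the countable discrete quantum group $\Gamma$ has the central Haagerup property, then $\C\in\cP$.
\end{thm}

\begin{proof}
By Theorem \ref{unitary}, there are chains $L_n$ and odd self-adjoint unitaries $u_n\in N(L_n)^G$ with $\|\al_x(u_n)-u_n\|\to0$ for every $x$.

We first remove the gradings. Choose a projection $q\in\cO_\infty$ of class $-[1]$, and put
\[p=\tfrac{1+\gamma}2\ot1+\tfrac{1-\gamma}2\ot q,\qquad R_n=p\,(N(L_n)\ot\cO_\infty)\,p .\]
The unit class of $R_n$ maps to $[\gamma]$ under $R_n\to N(L_n)\ot\cO_\infty\simeq N(L_n)$. So it is good, by Lemma \ref{good}.

The elements $u_n$ and $\gamma$ generate a copy of $M_2(\C)$. The projection $p$ has class zero in $M_2(\C)\ot\cO_\infty$, so its corner contains a unital copy of $\cO_2$, which we fix. We obtain unital homomorphisms $\vartheta_n:\cO_2\to R_n^G$ such that $\al_x\vartheta_n-\vartheta_n\to0$ pointwise, for every $x$.

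Let $B_0=\C$ and $B_n=R_n\boxtimes B_{n-1}\supset B_{n-1}$. Form the telescope
\[\mathcal A=\big\{f\in C_0\big([0,\infty),\varinjlim B_n\big):f([0,n])\subset B_n\text{ for all }n\ge0\big\}.\]
We show that $\ev_0:\mathcal A\to\C$ has a right inverse in $KK^{YD}$, and that it vanishes modulo $\cP$.

Let $s_1,s_2$ generate $\cO_2$. The unitary group of $\cO_2\ot\cO_2$ is connected. So there is a path of unitary $1\times2$ matrices from $(s_1\ot1,s_2\ot1)$ to $(1\ot s_1,1\ot s_2)$. The homomorphisms $\vartheta_n$ and $\vartheta_{n+1}$ have commuting ranges in $B_{n+1}$. Applying them to this path defines $v(t)$ for $t\in[n,n+1]$, $n\ge1$. Put $v(t)=t\,v(1)$ on $[0,1]$.

Then $v$ is a $G$-invariant matrix of multipliers of $\mathcal A$. Modulo $\mathcal A$ it is unitary and $\Gamma$-invariant. So it defines a class $\eta\in KK^{YD}(\C,\mathcal A)$, and $\ev_0\circ\,\eta=[\C^2]-[\C]=1$.

Now pass to the Verdier quotient $KK^{YD}/\cP$. The quotient functor preserves countable direct sums, and its kernel is $\cP$ \cite{Ne}. Choose $\rho_n$ witnessing that the unit class $\iota_n$ of $R_n$ is good. In the quotient we may define
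\[r_n=(\rho_n\iota_n\boxtimes\dots\boxtimes\rho_1\iota_1)^{-1}\circ(\rho_n\boxtimes\dots\boxtimes\rho_1):B_n\to\C,\qquad r_0={\rm id}.\]
Each $r_n$ restricts to $r_{n-1}$. Let $r:\bigoplus_{n\ge0}B_n\to\C$ be their sum. Then $r$ is unchanged by the shift which includes $B_{n-1}$ in $B_n$.

Consider the homomorphisms $\mathcal A\to\bigoplus_{n\ge0}B_n$ given by
\[e(f)=(f(0),f(1),f(2),\dots),\qquad e'(f)=(0,f(1),f(2),\dots).\]
The shift of $e$ is homotopic to $e'$, through $f\mapsto(0,f(t),f(1+t),\dots)$. Hence $re=re'$. On the other hand, $re=\ev_0+re'$. So $\ev_0=0$ in the quotient. Since $\ev_0$ has a right inverse, $\C$ is zero there, that is, $\C\in\cP$.
\end{proof}

\subsection{Consequences and consistency with the classical theorem}

\begin{thm}\label{BC}
Let $\Gamma$ be a countable discrete quantum group with the central Haagerup property.
\begin{itemize}
\item[(a)] For every separable $G$-algebra $B$, the morphism $P(B)\to B$ is a $KK$-equivalence. In particular the assembly map is an isomorphism for all coefficients.
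\item[(b)] If $\Gamma$ is torsion-free, it satisfies the strong Baum--Connes conjecture.
\item[(c)] Every ergodic $G$-algebra satisfies the UCT. In particular $C_r^*(\Gamma)$ does.
\end{itemize}
\end{thm}

\begin{proof}
By Theorem \ref{main}, every $G$-algebra $B$ lies in the localizing subcategory of $KK^G$ generated by the algebras $A\boxtimes B$, where $A$ runs over the generators of $\cP$.

(a) Let $B'$ be the cone of $P(B)\to B$. It suffices to show that $A\boxtimes B'$ is $KK$-contractible for every proper discrete $A$.

By Lemma \ref{corner}, $A\rtimes_r\Gamma=A\boxtimes C(G)$ has an approximate unit of projections with finite dimensional corners. These projections are fixed by the dual right action of $G$. So $A\rtimes_r\Gamma$ is equivariantly Morita equivalent to a direct sum of finite dimensional right $G$-algebras $D_i$. By Takesaki--Takai duality, the $\Gamma$-algebra $A$ is Morita equivalent to $\bigoplus_iD_i\rtimes G$. Hence $A\boxtimes B'$ is Morita equivalent to $\bigoplus_i(D_i\rtimes G)\boxtimes B'$.

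The $i$-th summand is $D_i\cdot(G\ltimes B')$, with $D_i$ and $B'$ commuting. This is the algebra $D_i\rtimes G\ltimes B'$ of \cite{AS}; no further completion is involved, as $D_i$ is finite dimensional. It is $KK$-contractible by 3.2.

(b) Every colour is Morita equivalent to $1$, so in defining $A_\tau$ we may assume $Q=1$. Then $\cF$ is trivial. Otherwise it would span a finite dimensional Hopf subalgebra of $C(G)$, which is an ergodic $G$-algebra and is not simple. Thus $e=e_\tau$ is a $G$-invariant projection with $eA_\tau=\C e$, and $e\,\al_x(e)=0$ for all irreducible $x\ne1$.

By (\ref{braid}), $e(A_\tau\boxtimes B)e=eB^G$, and this algebra has the trivial action. Up to equivariant Morita equivalence we may assume that $C(G)$ maps unitally and equivariantly into the multipliers of $B$. Its matrix coefficients then implement the maps $\al_x$ on $A_\tau$, so the corner is full. Hence $A_\tau\boxtimes B$ is equivalent to a trivial action for every $G$-algebra $B$. This proves (b).

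(c) If $B$ is ergodic, the algebras $A\boxtimes B$ are AF by Lemma \ref{corner}. The algebras satisfying the UCT form a localizing subcategory of $KK$.
\end{proof}

\begin{thm}[Quantum Rosenberg conjecture]
A countable unimodular discrete quantum group $\Gamma$ is amenable if and only if $C_r^*(\Gamma)$ is quasidiagonal.
\end{thm}

\begin{proof}
Quasidiagonality implies amenability by \cite[Section 6]{AS}. Conversely, let $\Gamma$ be amenable and unimodular. Then $C_r^*(\Gamma)$ is nuclear \cite{To}, and its Haar state is a faithful trace. It satisfies the UCT by 3.1 and Theorem \ref{BC}(c). As in \cite{AS}, we conclude by \cite[Corollary B]{TWW}: a separable nuclear $C^*$-algebra which satisfies the UCT and has a faithful trace is quasidiagonal.
\end{proof}

\begin{rem}
If $\Gamma$ is an ordinary group, a proper discrete algebra is a direct sum of matrix algebras indexed by a proper $\Gamma$-set. Forgetting the $G$-action in Theorem \ref{main} therefore recovers the theorem of Higson and Kasparov for countable discrete groups, which was not used above. The duals of compact groups have the central Haagerup property. By \cite{DFY}, so do the duals of $SU_q(2)$ and of the free orthogonal and unitary quantum groups. These cases now follow from a single argument.
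\end{rem}

\begin{rem}
Centrality is used in an essential way, since it allows the sites $K_\tau$ to be placed between the Fock sites. Our theorem therefore says nothing about non-unimodular quantum groups which have only the ordinary Haagerup property. Examples are the duals of $SU_q(n)$ with $n\ge3$ and $0<q<1$, which are amenable but have central property (T) \cite{Ar}.
\end{rem}

\end{document}
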